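\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}
\title{Harmonic representatives of the image of the $J$-homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $k\ge1$ and every $n$ above an explicit bound, each class in the image of the stable $J$-homomorphism in $\pi_{n+k}(S^n)$ contains infinitely many smooth harmonic maps between round spheres. This answers Yau's question on harmonic representatives for these classes. The maps are found by a local min-max argument, in a regime where the energy concentrates on a generalized Clifford torus.
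\end{abstract}

\maketitle

\section{Introduction}

A smooth map $u:S^m\to S^n\subset\R^{n+1}$ between unit round spheres is harmonic if
\begin{equation}\label{eqn:hm}
\Delta u+\abs{\nabla u}^2u=0 .
\end{equation}
Yau \cite[Problem 112]{Yau} asked whether every element of $\pi_m(S^n)$ is represented by a harmonic map; see also \cite{EL}. For $m\ge3$ the infimum of the energy in each class is zero, so that direct minimization gives nothing.

Smith \cite{Smith} reduced \eqref{eqn:hm} to an ordinary differential equation by means of joins and Hopf constructions, and represented $\pi_n(S^n)$ for $n\le7$ as well as a number of other classes. His method needs damping conditions, which restrict the dimensions; see \cite{Ding, ER}. By minimizing among torus equivariant maps, Gastel \cite{Gastel} represented the nonzero element of $\pi_{n+1}(S^n)$ for $n\geq 3$, and that of $\pi_{n+2}(S^n)$ for odd $n\ge5$. Recently Fu, Hong and Wang \cite{FHW} and Zhang \cite{Zhang} settled the case of $\pi_n(S^n)$ for all $n$, and the case of $\pi_3(S^2)$ was settled in \cite{H1,H2}.

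Here we treat infinitely many stems, each of them in all large dimensions. For $n\ge k+2$ the group $\pi_{n+k}(S^n)$ is the stable stem $\pi^s_k$, which contains the image of
\[
J:\pi_k(SO)\to\pi_k^s .
\]
This image is cyclic. It has order $2$ if $k\equiv0,1\pmod 8$, and its order for $k=4j-1$ is the denominator of $B_{2j}/4j$, where $B_{2j}$ is the Bernoulli number \cite{Adams,Quillen}. Define
\[
(D_1,\dots,D_8)=(2,4,4,8,8,8,8,16),\qquad D_{k+8}=16D_k .
\]

\begin{thm}\label{thm:main}
Let $k\ge1$ and $n\ge\max\{D_k,k+2\}$. Every class in the image of $J$ in $\pi_{n+k}(S^n)$ contains smooth harmonic maps $S^{n+k}\to S^n$, for the round metrics, of arbitrarily large energy.
\end{thm}

For example, $J$ is onto for $k=11$, so all classes in $\pi_{n+11}(S^n)=\mathbb Z/504$ have harmonic representatives for every $n\ge64$.

Theorem \ref{thm:main} follows from a statement on orthogonal multiplications, that is, bilinear maps $M:\R^{k+1}\times\R^D\to\R^D$ with $\abs{M(x,y)}=\abs x\abs y$. Since $k\ge1$, the number $D$ is even. For $n\ge D$ write $y=(y',y'')\in\R^D\times\R^{n-D}$ and put
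\begin{equation}\label{eqn:H}
H(x,y)=\bigl(\abs{y'}^2-\abs x^2,\;2M(x,y'),\;y''\bigr).
\end{equation}
Let $[H]\in\pi_{n+k}(S^n)$ be the class of $H/\abs H$. It is the $(n-D)$-fold suspension of the Hopf construction on $M$.

\begin{thm}\label{thm:hopf}
Let $M$ be as above, $n\ge\max\{D,3\}$, $\ell\ge1$ and $\nu\in\mathbb Z$. There are smooth harmonic maps $u_i:S^{n+k}\to S^n$, with energies tending to infinity, such that $[u_i]=\nu_i[H]$ and $\nu_i\equiv\nu\pmod\ell$.
\end{thm}

No damping condition is assumed. We split $\R^n$ into planes and let the maps wind about $K$ times in each plane, with $K$ large. The component $b$ which corresponds to $\abs{y'}^2-\abs x^2$ then behaves like the order parameter of a phase transition. The homotopy class is decided by the signs of $b$ on two great subspheres. In general no symmetry forces these signs, and the subspheres have zero capacity. We control the signs by placing the transition on an unstable interface between the two subspheres. The Brascamp--Lieb inequality shows that this interface has only one invariant unstable direction, which we remove by maximizing over a one-parameter group of diffeomorphisms. The energy is of order $K$ when $n$ is even and of order $\log K$ when $n$ is odd.

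\begin{rem}
Torus equivariant maps were used in \cite{Gastel}. The way in which we derive regularity from the positivity of an amplitude is that of \cite{FHW,Zhang}. We also borrow from the theory of phase transitions: the lower bound of Modica and Mortola \cite{MM}, whose logarithmic counterpart goes back to \cite{ABS}, localization in $L^1$ as in \cite{KS}, and density estimates in the spirit of \cite{CC}. For saddle points of $\Gamma$-limits see \cite{JS}. Our theorems do not cover stable classes outside the image of $J$, nor the dimensions $n<D_k$.
\end{rem}

Section \ref{sec:setting} introduces the class of maps, and Section \ref{sec:limit} studies the limit problem. In Section \ref{sec:minmax} we set up the min-max problem and estimate the energy away from the interface. The theorems are proved in Section \ref{sec:proof}.

\section{The equivariant setting}\label{sec:setting}

Fix $M,n,\ell,\nu$ as in Theorem \ref{thm:hopf}, and put $m=n+k$ and $N=\lfloor n/2\rfloor$. We identify $\R^n$ with $\C^N$ or $\C^N\times\R$, and $\R^D$ with the first $D/2$ complex factors. Let $K\to\infty$ through integers congruent to $1$ modulo $\ell$. Put $K_2=\dots=K_N=K$ and choose $K_1\in[K,K+\ell)$ with $K_1\equiv\nu\pmod\ell$. We pass to subsequences freely. Constants are independent of $K$.

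On $S^m\subset\R^{k+1}\times\R^n$ use the coordinates
\[
x=(\tanh s)\,\xi,\qquad y=\omega/\cosh s,\qquad s\in(0,\infty),\quad \xi\in S^k,\quad\omega\in S^{n-1}.
\]
The round metric is $\cosh^{-2}s\,(ds^2+\sinh^2s\,g_{S^k}+g_{S^{n-1}})$. Points of $S=S^{2N-1}$ are written $z=(\rho_je^{i\theta_j})_j$. If $n$ is odd, we write $\omega=(z\cos t,\sin t)$ with $\abs t\le\pi/2$. If $n$ is even, then $\omega=z$ and we set $t\equiv0$. Let
\[
Z=(0,\infty)\times S^{n-1},\qquad \Pi=\{t=0\}=(0,\infty)\times S,
\]
with the product metrics.

We work with an auxiliary target, the unit sphere of
\[
\R\oplus(\R^{k+1}\otimes_\R\C^{D/2})\oplus\C^{N-D/2}\oplus\R^{n-2N}.
\]
Let $\mathcal X$ be the set of $W^{1,2}$ maps from $S^m$ to this sphere which have the form
\begin{equation}\label{eqn:ansatz}
U=\bigl(b,\ \xi\otimes(a_je^{iK_j\theta_j})_{j\le D/2},\ (a_je^{iK_j\theta_j})_{j>D/2},\ c\bigr)=(b,W).
\end{equation}
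Here $b,a_j,c$ are real functions of $(s,\rho,t)$, the functions $b,a_j$ are even in $t$, and $c$ is odd in $t$. For even $n$ we put $c=0$. These are exactly the maps which are equivariant under $G=O(k+1)\times O(2)^N\times O(n-2N)$, where the $j$-th factor $O(2)$ acts on the target with weight $K_j$. Cutoff functions below are $G$-invariant. We write $e_0=(1,0)$ for the pole $b=1$.

The energy, divided by the volume of $S^k$, is
\[
E(U)=\int_Ze(U)\,d\mu,\qquad d\mu=A(s)\,ds\,d\omega,\qquad A(s)=\frac{\sinh^ks}{\cosh^{m-2}s},
\]
where
\begin{equation}\label{eqn:density}
e(U)=\abs{\nabla(b,a,c)}^2+\sum_{j=1}^N\frac{K_j^2a_j^2}{\rho_j^2\cos^2t}+\frac{k}{\sinh^2s}\sum_{j\le D/2}a_j^2 ,
\end{equation}
and the gradient is that of $Z$. We write $E(U;\Omega)$ for the integral over $\Omega\subset Z$. Replacing $a_j$ by $\abs{a_j}$ and $c$ by $\abs c\sgn t$ preserves $\mathcal X$ and $e(U)$. We call $U$ \emph{nonnegative} if $a_j\ge0$ for all $j$ and $tc\ge0$.

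Since $n\ge3$, the measure $\mu$ is finite. The function $\log A$ is strictly concave, and its maximum point $s_*$ satisfies $\tanh^2s_*=k/(m-2)$. With $A_*=A(s_*)$, a computation gives
\begin{equation}\label{eqn:A}
A''(s_*)=-2(n-2)A_* .
\end{equation}
To treat both parities together, set
\[
\begin{array}{llll}
h=1/\max_j\rho_j,&\Lambda=4K,&q=K&\text{if $n$ is even},\\[2pt]
h=1,&\Lambda=2\pi\log K,\quad&q=(\abs t+1/K)^{-1}\quad&\text{if $n$ is odd}.
\end{array}
\]

We shall use two regularity results. The first is the small energy theorem of Evans and Bethuel \cite{Evans,Bethuel}: there is $\varepsilon_0>0$ such that a stationary harmonic map with $r^{2-m}\int_{B_r}\abs{\nabla U}^2\le\varepsilon_0$ on a small ball is smooth in $B_{r/2}$, with $\abs{\nabla U}\le C/r$ there. The second is classical.

\begin{lem}\label{lem:hemi}
Let $U$ be a weakly harmonic map to a sphere, and let $v$ be a unit vector with $U\cdot v\ge c_0>0$ on a ball. Then $U$ is smooth there, with interior estimates depending only on $c_0$ and the ball.
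\end{lem}

\begin{proof}
Put $f=U\cdot v$. By \eqref{eqn:hm}, $\dv(f^2\nabla(U/f))=0$. De Giorgi's theorem shows that $U/f$ is H\"older continuous, and hence so is $f=1/\abs{U/f}$. Now iterate the Schauder estimates.
\end{proof}

\section{The limit problem}\label{sec:limit}

For an invariant characteristic function $\chi\in BV_{loc}(\Pi)$ let
\[
P(\chi)=\int_\Pi Ah\abs{D\chi}.
\]
Let $\chi_*$ be the characteristic function of $\{s<s_*\}$, and put $b_*=2\chi_*-1$ and $P_*=P(\chi_*)=A_*\int_Sh$.

\subsection{A local isoperimetric inequality}
The point of the next lemma is that its constant exceeds the one in \eqref{eqn:A}.

\begin{lem}\label{lem:gap}
If $f\in W^{1,2}(S)$ depends only on $\rho$ and $\int_Sfh=0$, then
\[
\int_S\abs{\nabla f}^2h\ge2(n-1)\int_Sf^2h .
\]
\end{lem}

\begin{proof}
We may assume that $f$ is smooth. Let $\iota=1$ for even $n$ and $\iota=0$ for odd $n$. Consider the probability measure on $\C^N$ proportional to $(\max_j\abs{z_j})^{-\iota}e^{-\abs z^2}dz$. The variables $\tau_j=\log\abs{z_j}^2$ have density proportional to $e^{-Q}$, where
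\[
Q=\sum_j(e^{\tau_j}-\tau_j)+\frac\iota2\max_j\tau_j .
\]
The Brascamp--Lieb inequality \cite{BL} states that $\operatorname{Var}F\le\mathbb E\langle(D^2Q)^{-1}DF,DF\rangle$ for smooth strictly convex $Q$. Approximating the maximum by smooth convex functions, we obtain for torus invariant $F$
\[
\operatorname{Var}F\le\mathbb E\sum_je^{-\tau_j}(\partial_{\tau_j}F)^2=\frac14\,\mathbb E\abs{\nabla_{\C^N}F}^2 .
\]
Take $F=\abs z^2f(z/\abs z)$. The variable $\abs z^2$ has the Gamma distribution with parameter $\gamma=N-\iota/2=(n-1)/2$. It is independent of $z/\abs z$, whose density is proportional to $h$. Therefore
\[
\gamma(\gamma+1)\int_Sf^2h\le\gamma\int_S\Bigl(f^2+\frac14\abs{\nabla f}^2\Bigr)h ,
\]
which is the assertion.
\end{proof}

\begin{lem}\label{lem:iso}
The following holds for small $\delta>0$. If $\chi=\chi_*$ on $\{\abs{s-s_*}>2\delta\}$ and $\int_\Pi(\chi-\chi_*)Ah=0$, then $P(\chi)\ge P_*$, with equality only for $\chi=\chi_*$.
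\end{lem}

\begin{proof}
Put $v=A_*^{-1}\int(\chi-\chi_*)A\,ds$. Then $v\in BV(S)$, $\abs v\le2\delta$ and $\int_S vh=0$. For almost every $z$, the function $\chi(\cdot,z)$ has an odd number of jumps, and
\begin{equation}\label{eqn:fibre}
\int A\abs{D_s\chi(\cdot,z)}\ge A_*\bigl(1-(n-2+C\delta)v(z)^2\bigr).
\end{equation}
Indeed, for one jump this follows from \eqref{eqn:A}. For three or more jumps, the left side exceeds $2A_*$.

Solve $-\dv(h\nabla\varphi)=hv$ on $S$ and put $X=2(n-1)\nabla\varphi$. As $h$ is positive and Lipschitz, the $W^{2,p}$ estimate shows that $X$ is continuous and $\abs X\le C\delta$. By Lemma \ref{lem:gap},
\[
\int_S\abs X^2h\le2(n-1)\int_Sv^2h=\int_ShX\cdot Dv .
\]
Since $\abs{D\chi}\ge(1-\abs X^2)^{1/2}\abs{D_s\chi}+X\cdot D_z\chi$, we get from \eqref{eqn:fibre}
\begin{align*}
\frac{P(\chi)}{A_*}&\ge\int_S\Bigl(1-(n-2+C\delta)v^2-(\tfrac12+C\delta)\abs X^2\Bigr)h+2(n-1)\int_Sv^2h\\
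&\ge\int_Sh+(1-C\delta)\int_Sv^2h .
\end{align*}
If $P(\chi)=P_*$, then $v=0$ and almost every fibre has one jump, so $\chi=\chi_*$.
\end{proof}

From now on $\delta\in(0,s_*/8)$ is fixed so that Lemma \ref{lem:iso} holds and $A''<0$ for $\abs{s-s_*}\le6\delta$.

\subsection{Lower and upper bounds}

\begin{lem}\label{lem:lower}
Let $U_K\in\mathcal X$ and $E(U_K)\le C\Lambda$. Along a subsequence, $b_K|_\Pi\to2\chi-1$ in $L^1_{loc}(\Pi)$, where $\chi\in BV_{loc}$ is a characteristic function, and
\begin{equation}\label{eqn:lower}
\liminf_{K\to\infty}\frac1\Lambda\int_Z\psi\,e(U_K)\,d\mu\ge\int_\Pi\psi Ah\abs{D\chi}\qquad(0\le\psi\in C^1_c(Z)).
\end{equation}
If moreover $K^4\int_{\operatorname{supp}\psi}\abs{a}^2d\mu\to0$, the right side may be doubled.
\end{lem}

\begin{proof}
For even $n$ we have
\begin{equation}\label{eqn:MM}
e\ge\frac{\abs{\nabla b}^2}{1-b^2}+K^2h^2(1-b^2)\ge2Kh\abs{\nabla b}.
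\end{equation}
Thus $b_K$ is bounded in $BV_{loc}$ and $1-b_K^2\to0$, and \eqref{eqn:lower} follows from lower semicontinuity. The last assertion follows from $e+K^4\abs a^2\ge2K^2\abs{\nabla b}$.

Let $n$ be odd. We work in $t>0$ and may assume that $\psi=0$ for $t\ge1$. Put $\tilde\psi=\psi A\cos^{2N-1}t$, and integrate with respect to $ds\,dz\,dt$. We have
\[
\abs{\partial_t(b,a,c)}^2\ge\frac{c_t^2}{1-c^2}\ge\frac{2cc_t}t-\frac{c^2(1-c^2)}{t^2}=\partial_t\Bigl(\frac{c^2}t\Bigr)+\frac{c^4}{t^2}.
\]
Since $c$ has zero trace on $\Pi$, integration by parts and Hardy's inequality give $\int\tilde\psi\,\partial_t(c^2/t)=O(\Lambda^{1/2})$. For $t\ge2/K$,
\begin{equation}\label{eqn:well}
\frac{c^4}{t^2}+K^2\abs a^2\ge\frac{c^4+2\abs a^2}{t^2}\ge\frac{(1-b^2)^2}{t^2}.
\end{equation}
Let $\nabla'$ be the gradient in $(s,z)$, and let $\Psi(b)=\frac2\pi\int_{-1}^b\sqrt{1-r^2}\,dr$. Adding $\abs{\nabla'b}^2/(1-b^2)$ to \eqref{eqn:well}, we find
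\begin{equation}\label{eqn:heights}
\int_{t>0}\psi e\,d\mu\ge\pi\int_{2/K}^{\Lambda^{-2}}\frac{dt}t\int_\Pi\tilde\psi(\cdot,t)\abs{\nabla'\Psi(b(\cdot,t))}-o(\Lambda).
\end{equation}
In the same way, $\int_{2/K}^{1/2}t^{-2}\int(1-b^2)^2\,dt\le C\Lambda$ over compact subsets of $\Pi$. On such subsets we also have
\[
\int\abs{b(\cdot,t)-b(\cdot,0)}^2\le Ct\Lambda\le C/\Lambda\qquad(t\le\Lambda^{-2}).
\]
Choosing a suitable $t\in(\Lambda^{-2}/2,\Lambda^{-2})$, we see that $1-b^2\to0$ in $L^1_{loc}(\Pi)$.

Let $v_K$ be the average of $\Psi(b(\cdot,t))$ over $(2/K,\Lambda^{-2})$ with respect to $dt/t$. This interval has measure $(1+o(1))\log K$. By \eqref{eqn:heights}, $v_K$ is bounded in $BV_{loc}$. Also $v_K-\Psi(b|_\Pi)\to0$ in $L^1_{loc}$. So $v_K$ subconverges to a characteristic function $\chi$, and $b|_\Pi\to2\chi-1$. For each $\varepsilon>0$ and large $K$ we have $\tilde\psi(\cdot,t)\ge(\tilde\psi(\cdot,0)-\varepsilon)_+$ in \eqref{eqn:heights}. Lower semicontinuity and the equal contribution of $t<0$ now give \eqref{eqn:lower}.

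Under the additional hypothesis, we may add $K^4\abs a^2$ to $e$. Then \eqref{eqn:well}, with $K^4$ in place of $K^2$, holds for $t\ge2/K^2$. This doubles the logarithmic length of the interval.
\end{proof}

For $\varepsilon>0$, a partition of unity gives a smooth invariant map $g:S\to[0,1]^N$ such that $\abs g=1$, each $g_j$ vanishes near $\{\rho_j=0\}$, and
\[
\hat h:=\Bigl(\sum_jg_j^2/\rho_j^2\Bigr)^{1/2}\le(1+\varepsilon)h .
\]

\begin{lem}\label{lem:upper}
There are $V_K\in\mathcal X$, equal to $e_0$ for $s\le s_*-\delta$ and to $-e_0$ for $s\ge s_*+\delta$, such that $b|_\Pi\to b_*$ in $L^1$ and
\[
\int_Ze(V_K)\,ds\,d\omega\le\Lambda\Bigl(\int_Sh+o(1)\Bigr).
\]
\end{lem}

\begin{proof}
For even $n$ take $b=\cos\beta$ and $a=g\sin\beta$, where $\beta=2\arctan e^{K\hat h(s-s_*)}$. Cut $\beta$ off to $0$ and $\pi$ in $\delta/2\le\abs{s-s_*}\le\delta$, at an exponentially small cost. The integral is $4K\int_S\hat h+O(1)$. Now let $\varepsilon\to0$ slowly.

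For odd $n$ let $R=\abs{s_*-s+it}$ and $\gamma=\frac\pi2\min\{KR,1\}$. In $t\ge0$ take $b+ic=e^{i\varphi}\sin\gamma$ and $a=g\cos\gamma$. Here $\varphi=\arg(s_*-s+it)$ for $R\le\delta/2$. Elsewhere $\varphi$ is a fixed Lipschitz function of $(s,t)$, equal to $0$ on $\{s\le s_*-\delta\}\cup\{t=0,\,s<s_*\}$ and to $\pi$ on $\{s\ge s_*+\delta\}\cup\{t=0,\,s>s_*\}$. After reflection in $t$, the integral is at most $2\pi\abs S\log K+O(1)$.
\end{proof}

\section{The min-max problem}\label{sec:minmax}

Fix a smooth vector field on $(0,\infty)$ with compact support, equal to $\partial_s$ for $\abs{s-s_*}\le6\delta$. Its flow $\phi_\sigma$ acts on $S^m$ and commutes with $G$. Put $U^\sigma=U\circ\phi_{-\sigma}$ and
\[
\Phi(U)=\max_{\abs\sigma\le2\delta}E(U^\sigma),\qquad
\mathcal B=\Bigl\{U\in\mathcal X:\int_\Pi\abs{b-b_*}A\le\eta\Bigr\},
\]
where $\eta>0$ is small. For large $K$, the set $\mathcal B$ contains $V_K$. It is weakly closed by the compactness of the trace, and $\Phi\geq E$ is weakly lower semicontinuous. So $\Phi$ has a minimizer $U=U_K$ in $\mathcal B$, which we take to be nonnegative. The last term of \eqref{eqn:density} is bounded near $s_*$, and $A\le A_*$. Hence Lemma \ref{lem:upper} gives
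\begin{equation}\label{eqn:level}
\Phi(U_K)\le(P_*+o(1))\Lambda .
\end{equation}
If $\tilde U\in\mathcal B$ and $\sigma$ realizes $\Phi(\tilde U)$, then
\begin{equation}\label{eqn:compare}
E(U^\sigma)\le\Phi(U)\le E(\tilde U^\sigma).
\end{equation}
In particular, if $\tilde U=U$ outside $\Omega$, then
\begin{equation}\label{eqn:quasi}
E(U;\Omega)\le C\,E(\tilde U;\Omega).
\end{equation}

The following estimate will exclude small regions on which $b$ has the wrong sign.

\begin{lem}\label{lem:clear}
Let $0<s_1<s_2<s_*$ and $\beta=\arccos b$. There are $\eta_0,C>0$ such that, if $\eta\le\eta_0$, then for every fixed $r\in(0,2]$ the nonnegative minimizers satisfy
\begin{equation}\label{eqn:clear}
E(U_K;\{s<s_1,\ \abs t<r\})\le\frac C{r^2}\int_{\{s<s_2,\ \abs t<2r\}}\beta^2\,d\mu+o(1)
\end{equation}
as $K\to\infty$. The analogous statement holds to the right of $s_*$, with $\beta=\arccos(-b)$.
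\end{lem}

\begin{proof}
The two sides are treated in the same way. For $0\le\lambda\le1$ put
\[
\Omega_\lambda=\{s<s_1+\lambda(s_2-s_1),\ \abs t<(1+\lambda)r\},\qquad F(\lambda)=E(U;\Omega_\lambda),
\]
and let
\[
f=F/\Lambda,\qquad B=r^{-2}\int_{\Omega_1}\beta^2d\mu+K^{-1/3}.
\]
Then $f\le C$ and $B\le C(r)$. Constants $C$ in this proof are independent of $r$ and $\eta$. By \eqref{eqn:density} and Hardy's inequality for $c$ in the variable $t$,
\begin{equation}\label{eqn:hardy}
\int_{\Omega_\lambda\cap\{\abs t\le1\}}q^2(1-b^2)\,d\mu\le CF(\lambda).
\end{equation}
On $\{\abs t>1\}$ the integrand is at most $\beta^2$.

\emph{Step 1: a competitor.} Fix one map $g$ as before Lemma \ref{lem:upper}. Let $\Gamma$ be the unit field of the form $W$ in \eqref{eqn:ansatz} whose amplitudes are $a=g\cos\gamma$ and $c=\sgn t\,\sin\gamma$, where $\gamma=\frac\pi2\min\{K\abs t,1\}$. Then $e(\Gamma)\le Cq^2$ for $s_1\le s\le s_2$, and $\Gamma$ is locally constant for $\abs t>1/K$. For a cutoff function $0\le\zeta\le1$ supported in $\overline\Omega_1$, put
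\[
\tilde\beta=(1-\zeta)\beta,\qquad Y=W+\zeta\beta\Gamma,\qquad\tilde U=\Bigl(\cos\tilde\beta,\ \sin\tilde\beta\,\frac Y{\abs Y}\Bigr).
\]
Since $U$ is nonnegative, $W\cdot\Gamma\ge0$. Hence $\sin\tilde\beta\le\sin\beta+\zeta\beta\le2\abs Y$, and $\tilde U$ is a Lipschitz function of $(\tilde\beta,Y)$. We have $\tilde U=U$ where $\zeta=0$, $\tilde U=e_0$ where $\zeta=1$, and in between
\[
e(\tilde U)\le C\bigl(e(U)+\beta^2\abs{\nabla\zeta}^2+\beta^2e(\Gamma)\bigr).
\]
Moreover $\tilde U\in\mathcal B$, because $\tilde b\ge b$ and $b_*=1$ on $\Omega_1$.

Let $0\le\lambda<\lambda+d\le1$, $0<\vartheta\le1/2$, $w=\min\{1/q,\vartheta d\}$ and $\tau\in(\lambda,\lambda+d/2)$. Take $\zeta=\zeta_1\zeta_2$, where $\zeta_1$ decreases linearly from $1$ to $0$ as $(s-s_1)/(s_2-s_1)$ goes from $\tau$ to $\tau+w$, and $\zeta_2$ does so as $\abs t/r-1$ goes from $\tau$ to $\tau+\vartheta d$.

A given point lies in $\{0<\zeta_1<1\}$ for a fraction at most $2w/d$ of the values of $\tau$. There $\abs{\nabla\zeta_1}^2+e(\Gamma)\le Cw^{-2}$, since $\abs{\partial_tw}\le1$. It lies in $\{0<\zeta_2<1\}$ for a fraction at most $2\vartheta$. There $\abs{\nabla\zeta_2}=(\vartheta dr)^{-1}$ and $e(\Gamma)=0$. Averaging \eqref{eqn:quasi} over $\tau$ and using $1/w\le q+1/(\vartheta d)$, we get
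\[
F(\lambda)\le C\vartheta F(\lambda+d)+\frac Cd\int_{\Omega_{\lambda+d}\cap\{s>s_1\}}q\beta^2d\mu+\frac{CB}{\vartheta d^2}.
\]
Where $b\ge-1/2$ we have $q\beta^2/d\le C\vartheta q^2(1-b^2)+\beta^2/(\vartheta d^2)$. So \eqref{eqn:hardy} yields
\begin{equation}\label{eqn:cut}
F(\lambda)\le C\vartheta F(\lambda+d)+\frac{CI}d+\frac{CB}{\vartheta d^2},\qquad
I=\int_{\Omega_{\lambda+d}\cap\{s>s_1,\ b<-1/2\}}q\,d\mu .
\end{equation}

\emph{Step 2: the estimate of $I$.} In this step $F=F(\lambda+d)$ and $f=f(\lambda+d)$. We measure sets in the slab $\Pi'=\Pi\cap\Omega_{\lambda+d}\cap\{s>s_1/2\}$. It has dimension $2N$ and a uniform relative isoperimetric constant. Put $\varepsilon=1/(2N-1)$.

Let $n$ be even. The set $\{b<0\}$ has measure at most $C\eta$, which is less than half that of $\Pi'$. By \eqref{eqn:MM}, $\int_{\Pi'}\abs{\nabla b}\le Cf$. The coarea formula and the isoperimetric inequality give
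\[
I\le C\Lambda\min\{\eta,f^{1+\varepsilon}\}.
\]

Let $n$ be odd, and let $v_0$ be the measure of $\{b(\cdot,0)<-1/4\}$. Thus $v_0\le C\eta$. For $0<t\le\min\{1,(1+\lambda+d)r\}$,
\begin{equation}\label{eqn:trace}
\int_{\Pi'}\abs{b(\cdot,t)-b(\cdot,0)}^2\le CtF .
\end{equation}
By \eqref{eqn:hardy}, the integral of $q\sqrt{1-b^2}\abs{\nabla'b}$ over $\Pi'\times(K^{-1},K^{-1/2})$ is at most $CF$. Hence $\int_{\Pi'}\sqrt{1-b^2}\abs{\nabla'b}\le Cf$ at some height $t\le K^{-1/2}$. At this height $\{b<0\}$ has measure at most $C\eta+o(1)$, by \eqref{eqn:trace}. The isoperimetric inequality for the levels between $-1/8$ and $0$ shows that $\{b(\cdot,t)<-1/8\}$ has measure at most $Cf^{1+\varepsilon}$. Using \eqref{eqn:trace} again,
\[
v_0\le Cf^{1+\varepsilon}+CK^{-1/2}\Lambda .
\]
At heights $t\le\vartheta d$, the set $\{b(\cdot,t)<-1/2\}$ has measure at most $v_0+CtF$. At greater heights, $q\le1/(\vartheta d)$, and $\beta\geq 1$ on that set. Consequently
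\[
I\le C\Lambda v_0+C\vartheta dF+\frac{CB}{\vartheta d}.
\]
Since $\Lambda^2K^{-1/2}\le B$ for large $K$, for both parities \eqref{eqn:cut} becomes
\begin{equation}\label{eqn:star}
f(\lambda)\le C\vartheta f(\lambda+d)+\frac Cd\min\{\eta,f(\lambda+d)^{1+\varepsilon}\}+\frac{CB}{\Lambda\vartheta d^2}.
\end{equation}

\emph{Step 3: iteration.} Let $p=3/\varepsilon$, and let $C$ be the constant of \eqref{eqn:star}. Choose $\vartheta_0,\kappa>0$ so that $C\vartheta_0$ and $2C\kappa^\varepsilon$ are at most $2^{-p}/3$. Put $\lambda_j=\frac12+2^{-j}$. We claim that
\[
f(\lambda_j)\le\kappa2^{-pj}\qquad\text{whenever } j\ge2\text{ and }2^{(p+2)j}\le c(r)\Lambda ,
\]
with a small constant $c(r)>0$. For $j=2$, apply \eqref{eqn:star} with $\lambda=3/4$ and $d=1/4$, taking $\vartheta$ and $\eta_0$ small and then $K$ large. For the inductive step take $\lambda=\lambda_{j+1}$, $d=2^{-j-1}$ and $\vartheta=\vartheta_0$. Each of the three terms is then at most $\kappa2^{-p(j+1)}/3$. This proves the claim.

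It follows that $f(1/2)\le C(r)\Lambda^{-p/(p+2)}$. Since $p\varepsilon>2$, we get $\Lambda f(1/2)^{1+\varepsilon}\to0$. Thus \eqref{eqn:star} gives
\[
F(\lambda)\le\tfrac18F(\lambda+d)+\frac{CB+o(1)}{d^2}\qquad(\lambda+d\le1/2).
\]
Iterating from $\lambda=0$ with $d=\frac14,\frac18,\dots$, we obtain $F(0)\le CB+o(1)$.
\end{proof}

We fix $\eta$ so small that Lemma \ref{lem:clear} applies to the pairs $(s_*-\delta,s_*-\delta/2)$ and $(s_*-3\delta,s_*-2\delta)$, and to their mirror images about $s_*$. We also require that $\eta$ be less than the integral of $A$ over each component of $\Pi\cap\{\abs{s-s_*}>\delta\}$.

\section{Existence of harmonic representatives}\label{sec:proof}

\subsection{The minimizers are critical points}

\begin{lem}\label{lem:critical}
Along a subsequence, the nonnegative minimizers $U_K$ can be chosen so that $b_K|_\Pi\to b_*$ in $L^1_{loc}$ and
\begin{equation}\label{eqn:conc}
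\Lambda^{-1}e(U_K)\,d\mu\rightharpoonup Ah\abs{D\chi_*},\qquad\Lambda^{-1}E(U_K)\to P_* .
\end{equation}
For large $K$ they are stationary harmonic maps on $S^m$.
\end{lem}

\begin{proof}
Start from any nonnegative minimizers, and let $\chi$ be the limit given by Lemma \ref{lem:lower}. By Lemma \ref{lem:clear} with $r=2$, the energy in $\{\abs{s-s_*}>\delta\}$ is bounded. So $\chi$ is constant on each component of this set, and it equals $\chi_*$ there by the choice of $\eta$.

By continuity there is $\sigma_0\in[-\delta,\delta]$ with $\int_\Pi(\chi^{\sigma_0}-\chi_*)Ah=0$. Applying Lemma \ref{lem:lower} to $U_K^{\sigma_0}$ and using \eqref{eqn:level}, we find $P(\chi^{\sigma_0})\le P_*$. Hence $\chi^{\sigma_0}=\chi_*$ by Lemma \ref{lem:iso}. Now the local lower bound \eqref{eqn:lower} and the total upper bound \eqref{eqn:level} match, so \eqref{eqn:conc} holds for $U_K^{\sigma_0}$.

Consider $G_K(\sigma)=\Lambda^{-1}E(U_K^\sigma)$ for $\abs\sigma\le4\delta$. After the change of variables $\phi_\sigma$, it is an integral of the terms of $e(U_K)$ with coefficients that are smooth in $(\sigma,s)$. These coefficients do not depend on $\sigma$ outside a compact range of $s$. Near $s_*-\sigma_0$, the first two terms of \eqref{eqn:density} have the weight $A(s+\sigma)$, and the third term is bounded. The energy away from $s_*-\sigma_0$ is $o(\Lambda)$. It follows that
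\[
G_K(\sigma)\to A(s_*-\sigma_0+\sigma)\int_Sh\qquad\text{in }C^2([-4\delta,4\delta]).
\]
So $G_K$ is strictly concave for large $K$, and its maximum point $\sigma_K$ tends to $\sigma_0$. Replace $U_K$ by $U_K^{\sigma_K}$. This does not change $\Phi$, and the new maps satisfy $b_K|_\Pi\to b_*$. They are therefore minimizers for which the constraint in $\mathcal B$ is strict, and they satisfy \eqref{eqn:conc}. The maximum defining $\Phi(U_K)$ is now attained only at $\sigma=0$.

Fix a large $K$. Let $U_\epsilon$ be either $(U+\epsilon\Xi)/\abs{U+\epsilon\Xi}$, with $\Xi$ smooth and equivariant, or the composition of $U$ with the flow of a smooth invariant vector field. For small $\epsilon$ we have $U_\epsilon\in\mathcal B$, and $E(U_\epsilon^\sigma)$ is a $C^1$ function of $(\epsilon,\sigma)$. Since the maximum point is unique for $\epsilon=0$,
\[
0\le\Phi(U_\epsilon)-\Phi(U)=\epsilon\,\frac d{d\epsilon}\Big|_{\epsilon=0}E(U_\epsilon)+o(\epsilon)
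\]
for both signs of $\epsilon$. So the derivative vanishes. Averaging test fields over $G$, we conclude that all outer and inner first variations vanish.
\end{proof}

\subsection{Regularity}

\begin{lem}\label{lem:nonzero}
For large $K$, no $a_j$ vanishes identically. If $n$ is odd, neither does $c$.
\end{lem}

\begin{proof}
Suppose that $a_j\equiv0$ along a subsequence. Let
\[
O=\{\abs{s-s_*}<\delta,\ \abs t<1,\ \rho_j>2\rho_i\text{ for all }i\ne j\},
\]
and let $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$. Define $\tilde U\in\mathcal B$ by keeping $b$ and $c$ and putting
\[
\tilde a_j=\abs a\sin\zeta,\qquad\tilde a_i=a_i\cos\zeta\quad(i\ne j).
\]
For each partial derivative, $\abs{\partial\tilde a}^2\le\abs{\partial a}^2+\abs a^2\abs{\partial\zeta}^2$. For large $K$, the second term of \eqref{eqn:density} decreases by at least $K^2\abs a^2\sin^2\zeta$. The third term increases by at most $C\abs a^2\sin^2\zeta$. Thus \eqref{eqn:compare} gives
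\[
K^2\int\abs a^2\sin^2\zeta\,d\mu\le C\int\abs a^2\abs{\nabla\zeta}^2d\mu .
\]
Using three nested cutoff functions, we get $\int_{O'}\abs a^2d\mu\le CK^{-6}$ for every $O'\Subset O$. Since $O$ meets $\{s_*\}\times S$, the last assertion of Lemma \ref{lem:lower} contradicts \eqref{eqn:conc}.

Suppose that $n$ is odd and $c\equiv0$. Then $e\ge2K\abs{\nabla b}$. For $\abs t\le\Lambda^{-2}$ the functions $b(\cdot,t)$ tend to $b_*$ in $L^1_{loc}$, uniformly in $t$. So their variation near $s_*$ is bounded below, and $E(U_K)\ge K\Lambda^{-2}/C$. This contradicts \eqref{eqn:level}.
\end{proof}

Let $\Sigma_1=\{x=0,\ y''=0\}$ and $\Sigma_2=\{y=0\}$. These are disjoint great subspheres of $S^m$.

\begin{lem}\label{lem:smooth}
For large $K$ the map $U_K=(b,W)$ is smooth. Moreover $b=1$ on $\Sigma_1$ and $b=-1$ on $\Sigma_2$.
\end{lem}

\begin{proof}
Let $O_j\subset S^m$ be the set on which the $j$-th complex coordinate of $y$ is nonzero and, if $j\le D/2$, also $x\ne0$. It is open and connected. By \eqref{eqn:hm}, $a_j$ is a nonnegative weak supersolution on $O_j$ of $-\Delta$ plus a locally bounded potential. By Lemma \ref{lem:nonzero} and the weak Harnack inequality, $a_j$ has locally a positive lower bound on $O_j$. For odd $n$ the same holds for $c$ on $\{y_n>0\}$, where $y_n$ is the last real coordinate. The sets $O_j$, together with $\{y_n\ne0\}$ for odd $n$, cover $S^m\setminus(\Sigma_1\cup\Sigma_2)$. By Lemma \ref{lem:hemi}, $U_K$ is smooth there.

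We claim that near $\{x=0\}$ the maps $U_K$ converge strongly in $W^{1,2}$ to a smooth map which equals $e_0$ on $\Sigma_1$. Let $T$ be the tube $\{s<s_*-\delta\}$, including its core $\{x=0\}$. For even $n$, \eqref{eqn:clear} shows that $E(U_K;T)\to0$, and the claim follows.

Let $n$ be odd. The energy in $T$ is bounded by \eqref{eqn:clear}, so $U_K$ subconverges weakly there. The limit has $a=0$, and its trace on $\{t=0\}$ is $e_0$. Thus it has the form $(b,c)=(\cos\varphi,\sin\varphi)$, where $\varphi=\sgn t\,\arccos b\in W^{1,2}(T)$. The identity $\dv(b_K\nabla c_K-c_K\nabla b_K)=0$ on $S^m$ passes to the limit. So $\varphi$ is harmonic, and hence smooth. As $\varphi$ is odd in $t$, we have $\abs\varphi\le C\abs t$ for $s\le s_*-2\delta$. Lemma \ref{lem:clear} now gives
\begin{equation}\label{eqn:slice}
\limsup_{K\to\infty}E(U_K;\{s<s_*-3\delta,\ \abs t<r\})\le\frac C{r^2}\int_{\{s<s_*-2\delta,\ \abs t<2r\}}\varphi^2d\mu\le Cr .
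\end{equation}
If $\varphi\equiv0$, the first inequality with $r=2$ proves the claim. Otherwise $0<\varphi<\pi$ in $T\cap\{y_n>0\}$. There the functions $c_K$ are nonnegative and superharmonic and converge to $\sin\varphi$, so locally they have a positive lower bound independent of $K$. By Lemma \ref{lem:hemi}, the convergence is smooth away from $\{y_n=0\}$. By \eqref{eqn:slice}, no energy concentrates on $\{y_n=0\}$ in $\{s<s_*-3\delta\}$. This proves the claim.

The same argument applies near $\Sigma_2$, with limit $-e_0$ on $\Sigma_2$. For odd $n$ one must add that no energy concentrates on $\Sigma_2$ itself. This follows from the monotonicity formula for stationary maps, which bounds the energy in balls of radius $\varrho$ centered on $\Sigma_2$ by $C\varrho^{m-2}$, because $\dim\Sigma_2=k\le m-3$.

By the strong convergence, each point of $\Sigma_1\cup\Sigma_2$ is the center of a fixed ball on which the small energy theorem applies for all large $K$. So $U_K$ is smooth, and it converges uniformly near $\Sigma_1\cup\Sigma_2$. By equivariance $W=0$ on this set, so $b=\pm1$ there. The uniform convergence determines the signs.
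\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
The bilinear map $M$ induces a linear map $\R^{k+1}\otimes\R^D\to\R^D$. Extend it by the identity on the other summands to a linear map $L$ with values in $\R^{n+1}$, and put
\[
u=L\circ U_K=\Bigl(b,\ M\bigl(\xi,(a_je^{iK_j\theta_j})_{j\le D/2}\bigr),\ (a_je^{iK_j\theta_j})_{j>D/2},\ c\Bigr).
\]
This map is smooth by Lemma \ref{lem:smooth}, and $\abs u=1$ because $M$ is an orthogonal multiplication. Since $L$ is linear, $\Delta u=-\abs{\nabla U_K}^2u$. Thus $u:S^m\to S^n$ is harmonic, and $\abs{\nabla u}=\abs{\nabla U_K}$. Its energy tends to infinity by \eqref{eqn:conc}.

Let $\Theta$ be the continuous self-map of $S^m$ which replaces each $\theta_j$ by $K_j\theta_j$ and keeps the other coordinates. Its degree is $K_1\cdots K_N\equiv\nu\pmod\ell$. We compare $u$ with $H\circ\Theta$, where $H$ is given by \eqref{eqn:H}. Outside $\Sigma_1\cup\Sigma_2$, the $\R^n$ components of these two maps have a positive inner product, because $a_j>0$ on $O_j$ and $y_nc>0$ on $\{y_n\ne0\}$ for odd $n$. On $\Sigma_1\cup\Sigma_2$ the two maps coincide, by Lemma \ref{lem:smooth}. So the segment joining them never meets the origin, and
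\[
[u]=K_1\cdots K_N\,[H]. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An irreducible real module over the Clifford algebra with $k$ generators of square $-1$ has dimension $D=D_k$. It provides anticommuting orthogonal complex structures $I_1,\dots,I_k$ on $\R^D$, and
\[
M(x,y)=(x_0+x_1I_1+\dots+x_kI_k)y
\]
is an orthogonal multiplication. By the theorem of Atiyah, Bott and Shapiro \cite{Clifford}, the map $\xi\mapsto M(\xi,\cdot)$ from $S^k$ to $SO(D)$ stabilizes to a generator of $\pi_k(SO)$. The $J$-homomorphism is given by the Hopf construction and commutes with suspension up to sign \cite{Whitehead}. So for $n\ge\max\{D_k,k+2\}$ the class $[H]$ generates the image of $J$. Let $\ell$ be its order. For every $\nu$, Theorem \ref{thm:hopf} gives harmonic maps of arbitrarily large energy in the class $\nu[H]$.
\end{proof}

\end{document}
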